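# Sharp stability of Cao's steady Kähler–Ricci soliton

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chau and Schnürer proved that Cao's steady soliton on $\mathbb C^n$ is stable under perturbations of the potential that decay like a power of the distance $d$, assuming bounded curvature and uniformly equivalent metrics. We remove both geometric assumptions and find the sharp growth conditions. They are $o(d)$ for convergence up to dilations, $o(\sqrt d)$ for convergence in the soliton's own gauge, and $o(1)$ for convergence of potentials. The soliton also attracts every Kähler metric asymptotic to it and, after rescaling, a large class of data far from it.

## 1. Introduction

On $\mathbb C^n$ put $s=\log|z|^2$ and $D_b(z)=e^{b/2}z$. We study the Kähler–Ricci flow
$$U_t=\log\det(U_{i\bar j}),\qquad \omega(t)=i\partial\bar\partial U(\cdot,t).\tag{1}$$
A *solution* is a function $U$ that is continuous for $t\ge0$, is smooth, strictly plurisubharmonic (psh) and solves (1) for $t>0$, and satisfies $U/s\to\infty$ as $|z|\to\infty$, uniformly on bounded time intervals. If $U$ is a solution, so are
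$$U(Az,t)+t\log|\det A|^2\quad(A\in GL_n(\mathbb C)),\qquad \Lambda^{-1}U(z,\Lambda t)-nt\log\Lambda\quad(\Lambda>0).\tag{2}$$

Cao's soliton [Ca] is $\omega_P=i\partial\bar\partial P$, where $P=p(s)$ and $\varphi=p'$ satisfies
$$\varphi^{n-1}\varphi'e^{\varphi}=e^{ns},\qquad \varphi(-\infty)=0.$$
At infinity $\varphi\sim ns$, and the distance to the origin is comparable to $s$. The flow from $P$ is $p(s-t)-nt^2/2$. For the flow from $P+u_0$, the normalised perturbation is therefore
$$u(z,t)=U(D_tz,t)+nt^2/2-P(z).$$

### Previous results

Chau and Schnürer [CS] proved that $u(t)\to0$ when $n\ge2$, $u_0$ is smooth, $u_0=O(s^{-\alpha})$ for some $\alpha>0$, and $\omega(0)$ has bounded curvature and is uniformly equivalent to $\omega_P$. To my knowledge this remains the best nonlinear stability theorem for Kähler perturbations of $\omega_P$ when $n\ge2$. Related results are the following.

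- Deruelle [De] proved dynamical stability for a class of strictly linearly stable steady solitons. His perturbations are Riemannian, uniformly small, and square integrable against an exponentially growing weight.
- Lavoyer and Thompson [LT], extending Naff and Ozuch [NO], proved *linear* stability of all steady gradient Kähler–Ricci solitons.
- L. Chen [Ch] proved nonlinear stability of asymptotically conical *expanding* Kähler solitons.
- For $n=1$, convergence to the cigar was studied in [Wu, Hs, MW].

### New results

The theorems hold for all $n\ge1$; novelty is claimed for $n\geq2$. They assume no symmetry and no curvature bound.

**Theorem A (sharp stability).** *Let $U_0=P+u_0$ be continuous and psh, with $u_0=o(s)$ at infinity. Then (1) has a unique solution with initial value $U_0$, and it exists for all time.*

1. *There is $b(t)=t+o(\sqrt t)$ such that $D_{b(t)}^*\omega(t)\to\omega_P$ in $C^\infty_{\rm loc}$.*
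2. *If $u_0=o(\sqrt s)$, then $D_t^*\omega(t)\to\omega_P$ in $C^\infty_{\rm loc}$. If $u_0=O(s^\alpha)$ with $-1\le\alpha<\frac12$, the rate is $O(t^{\alpha-1/2})$.*
3. *If $u_0=o(1)$, then $u(t)\to0$ uniformly on $\mathbb C^n$, with all covariant derivatives, and*
$$\sup|u(t)|\le\sup_{\{\varphi\ge nt/4\}}|u_0|+C(n,\sup|u_0|)\,e^{-nt/16}.$$
4. *Each of the three convergence statements fails if $o$ is replaced by $O$ in its hypothesis. This happens even for smooth $U(n)$-invariant metrics of bounded curvature that are arbitrarily uniformly close to $\omega_P$.*

Part 3 already contains the theorem of [CS]. Part 1 is a special case of the next theorem, whose data need not be near any soliton.

**Theorem B (universality).** *Let $h\in C^2$ satisfy $h''(r)\sim cr^\nu$ as $r\to\infty$, where $c>0$ and $\nu>-1$. Let $\sigma_0$ be continuous and psh on $\mathbb C^n\setminus0$, with $\sigma_0(\zeta z)=\sigma_0(z)+\log|\zeta|^2$ for $\zeta\in\mathbb C^*$. Let $U_0$ be continuous and psh on $\mathbb C^n$, with*
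$$U_0=h(\sigma_0)+o(h'(\sigma_0))\quad\text{at infinity}.$$
*Then (1) has a unique solution from $U_0$, and it exists for all time. For large $t$ define $r_t\to\infty$ by $h'(r_t)=nt$, and put $\Lambda_t=h''(r_t)/n$. There are $b(t)=r_t+o(\sqrt{r_t})$ and $B\in GL_n(\mathbb C)$ such that*
$$\Lambda_t^{-1}D_{b(t)}^*\omega(t)\to B^*\omega_P\quad\text{in }C^\infty_{\rm loc}.$$
*The matrix $B$ depends only on $\sigma_0$, and $B=I$ if $\sigma_0=s$.*

For example, Theorem B applies to $U_0=(\log_+\|z\|)^m$ for every complex norm and every $m>1$. The scalar curvature at the origin is asymptotic to a positive multiple of $t^{-\nu/(\nu+1)}$. So every rate $t^a$ with $a>-1$ occurs, always with Cao's soliton as the model.

**Theorem C (metric version).** *There are $\delta_0,\gamma,C>0$, depending only on $n$, with the following property. Let $\omega_0$ be a smooth Kähler form on $\mathbb C^n$ with $|\omega_0-\omega_P|_{\omega_P}\le\delta$ outside a compact set, where $0<\delta\le\delta_0$. Then $\omega_0$ has a potential from which (1) has a unique solution for all time. For large $t$ there are $A_t\in GL_n(\mathbb C)$ and $\lambda_t$ with $|\lambda_t-1|\le C\delta$ and*
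$$A_t^*\omega(t)-\lambda_t\omega_P=O(t^{-\gamma})\quad\text{in }C^\infty_{\rm loc}.$$
*If $|\omega_0-\omega_P|_{\omega_P}\to0$ at infinity, with no rate assumed, then $D_{b(t)}^*\omega(t)\to\omega_P$ in $C^\infty_{\rm loc}$ for suitable $b(t)$.*

### Method and quoted results

The region $\varphi\approx L$ reaches the tip at time $L/n$. We show that each time this region shrinks by a fixed factor, the flow gets twice as close to some soliton. The scheme is modelled on improvement of flatness [Sa] and on Brendle's neck improvement [Br]. We measure lower bounds through the Legendre transform. This makes both barrier inequalities linear and valid across the tip.

Let $\omega_{FS}$ be the form on $\mathbb P^{n-1}$ induced by $i\partial\bar\partial s$. Besides classical theory, we use three results.

**(R) Small perturbations.** Let $g$ be a smooth positive Hermitian matrix function on a backward parabolic cylinder. Let $w$ be a smooth solution of $w_t=\log\big(\det(g+w_{i\bar j})/\det g\big)$ with $g+w_{i\bar j}>0$. If $\sup|w|$ is small enough, then $\|w\|_{C^k}\le C_k\sup|w|$ on smaller cylinders. The constants depend only on the cylinders and on bounds for $g^{-1}$, $g$ and its derivatives. Indeed, Y. Wang's theorem [Wa, Theorem 1.1] makes $w$ small in $C^2$ and bounded in $C^{2,\alpha}$. One then writes the equation as $w_t=a^{i\bar j}w_{i\bar j}$ and applies Schauder estimates.

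**(I) Interior estimates** [SW]. A Kähler–Ricci flow that is uniformly equivalent to the Euclidean metric on a parabolic cylinder satisfies interior bounds for all derivatives.

**(F) The flow on projective space.** Put $\omega_\chi=\omega_{FS}+i\partial\bar\partial\chi$ and
$$E(\chi)=\log(\omega_\chi^{n-1}/\omega_{FS}^{n-1})+n\chi .$$
From any continuous $\omega_{FS}$-psh function, the normalised flow $\partial_v\chi=E(\chi)$ has a solution that is continuous for $v\ge0$, and smooth with $\omega_\chi>0$ for $v>0$ [ST, GZ]. As $v\to\infty$, $\omega_\chi$ converges smoothly to a Kähler–Einstein metric (Perelman, Tian–Zhu; see [CSz, Corollary 1]). By Bando–Mabuchi uniqueness, the limit is $B^*\omega_{FS}$ for some $B\in SL_n(\mathbb C)$.

## 2. Existence and uniqueness

**Proposition 1.** *Let $h$ be convex, with $h(r)/r\to\infty$ and $h(r+1)/h(r)\to1$. Let $U_0$ be continuous and psh with $U_0/h(s)\to1$ at infinity. Then a solution from $U_0$ exists for all time. On each interval $[0,T]$ it is unique, and $U/h(s)\to1$ uniformly.*

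The second-order estimates below follow the technique of [ST, GZ, DL].

*Proof.* Assume $U_0\ge0$. Put $\ell=\log(1+|z|^2)$, so that $\det\ell_{i\bar j}=e^{-(n+1)\ell}$, and put $C_m=\sup(m\ell-U_0)$.

*Two barriers.* On the ball $B(z_0,r)$, the function $-(n+1)(t+\delta)\log(1-|z-z_0|^2/r^2)+c(t)$ solves (1) if $c'=n\log((n+1)(t+\delta)/r^2)$. It blows up at the boundary. Comparing and letting $\delta\to0$ gives
$$U(z_0,t)\le\sup_{B(z_0,r)}U(\cdot,0)+nt\log\big((n+1)t/r^2\big).\tag{3}$$
Next, $(m-(n+1)t)\ell-C_m$ is a subsolution while $(n+1)t\le m-1$. By the growth condition it lies below every solution from $U_0$.

*Uniqueness.* Use (3) with $r=1$. At a point $z$ with $|z|$ large, use the lower barrier with $m$ a slope of $(1-\delta)h$ at $\ell(z)$. Together these show that every solution satisfies $U/h(s)\to1$, uniformly on $[0,T]$.

If $U$ and $V$ are two solutions, then $(1+\delta)U(z,t/(1+\delta))+nt\log(1+\delta)$ is a solution that dominates $V$ at $t=0$ and near infinity. It therefore dominates $V$ everywhere. Let $\delta\to0$ and exchange $U$ and $V$.

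*Approximation.* Given $R$, choose $k\ge R$ so large that $k(\ell-\log(1+R^2))>U_0$ on $|z|=2R$. Take the maximum of these two functions on $|z|\le2R$, and the first one outside. The result is psh, equals $U_0$ on $|z|\le R$, and is at least $m\ell-C_m$ for $m\le k$.

This function is a continuous potential in the class of $k\hat\omega$ on $\mathbb P^n$, where $\hat\omega=i\partial\bar\partial\ell$. Approximate it from above within $1/R$ by a smooth Kähler potential $U_0^R$. The Kähler–Ricci flow on $\mathbb P^n$ gives $U^R$ solving (1) for $t<k/(n+1)$, with $U^R-(k-(n+1)t)\ell$ smooth on $\mathbb P^n$.

For $0<\delta\le1$, $m<k$ and $(n+1)t\le\delta(m-1)$, we have
$$U^R\ge(1-\delta)U_0^R+(\delta m-(n+1)t)\ell-\delta C_m+nt\log\delta,\tag{4}$$
because the right side is a subsolution of slower growth. By (3) and (4), the functions $U^R$ are locally uniformly bounded.

*Second-order estimates.* Fix $T$, let $M=2(n+1)T+1<k$, and put
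$$f=\log(\omega^n/\hat\omega^n),\qquad X=\operatorname{tr}_\omega\hat\omega,\qquad Z=U^R-(M-(n+1)t)\ell+C_M.$$
Then $Z\ge0$ and $Z\to\infty$ at infinity. With $\Box=\partial_t-\Delta_\omega$,
$$\Box f=-(n+1)X,\qquad \Box Z=f-n+(M-(n+1)t)X,\qquad \Box\log\operatorname{tr}_{\hat\omega}\omega\le0.$$
The last inequality is the Aubin–Yau inequality, since $\hat\omega$ has positive bisectional curvature. Using $X\ge ne^{-f/n}$ and $\operatorname{tr}_{\hat\omega}\omega\le X^{n-1}e^f$, we get
$$\Box(tf+Z)\ge2f-n+ne^{-f/n},\qquad \Box(t\log\operatorname{tr}_{\hat\omega}\omega-Z)\le C(n).$$
At a positive-time minimum of $tf+Z$, the first inequality bounds $f$ below. The maximum principle thus gives
$$tf\ge-Z-CT,\qquad t\log\operatorname{tr}_{\hat\omega}\omega\le Z+CT .$$

By (I), a subsequence of $U^R$ converges locally smoothly for $t>0$. The limit attains $U_0$ continuously, by (3) and by (4) with $m=2$. It has the required growth by (4) with $\delta=1$. ∎

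In our applications $h$ grows polynomially. From now on, all solutions are therefore assumed to be bounded above by a polynomial in $s_+$ on bounded time intervals. Constants $C$ depend only on $n$ unless indicated.

## 3. Closeness to a soliton

Define $\theta$ by $\varphi'=\theta(\varphi)$. Integrating the soliton equation gives
$$\theta(x)=n\int_0^x(1-v/x)^{n-1}e^{-v}\,dv,\qquad \theta'+(n-1)\theta/x=n-\theta .$$
So $\theta$ is increasing and $0<\theta\le\min(x,n)$. It is a polynomial in $1/x$ with constant term $n$, plus a multiple of $x^{1-n}e^{-x}$. The function $\Gamma=x/\theta$ is smooth on $[0,\infty)$, and $\Gamma'\to1/n$ at infinity.

Put $a=\varphi^{-1}$ and $\beta(x)=x/n-a(x)$. Then
$$|\beta'(x)|=|1/n-1/\theta(x)|\le C/x.\tag{5}$$

For $\lambda\in[\frac12,2]$ and $L>0$ put
$$Q(r)=Q_{\lambda,L}(r)=\lambda p(r+a(L/\lambda))-\lambda p(a(L/\lambda)).$$
Then $Q(0)=0$, $Q'(0)=L$ and $Q''=\theta_\lambda(Q')$, where $\theta_\lambda(x)=\lambda\theta(x/\lambda)\le\min(x,2n)$. The Legendre transform $Q^*(x)=\sup_r(xr-Q(r))$ satisfies
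$$Q^*(x)=\int_L^x\frac{x-v}{\theta_\lambda(v)}\,dv,\qquad Q(r)+Q^*(x)-xr\ge\frac{(x-Q'(r))^2}{4n}.\tag{6}$$
Since $\partial_\lambda(1/\theta_\lambda(x))=-\lambda^{-2}\Gamma'(x/\lambda)$, at $x=Q'(r)$ we have
$$\partial_\lambda Q(r)=-\partial_\lambda Q^*(x)=\frac1{\lambda^2}\int_L^x(x-v)\Gamma'(v/\lambda)\,dv=O((x-L)^2),\qquad \partial_\lambda Q'(r)=O(|x-L|).\tag{7}$$

A *soliton flow* is a function $q(r,t)=\lambda p(r+r_0-t/\lambda)+c(t)$, with $c(t)$ chosen so that
$$q_t=\log q''+(n-1)\log q'-nr.$$
Then $q(s,t)$ solves (1). If $q(\cdot,0)=Q_{\lambda,L}$, then up to additive constants
$$q(r,t)=\begin{cases}Q_{\lambda,\tau}\big(r-\beta(L/\lambda)+\beta(\tau/\lambda)\big),&\tau=L-nt>0,\\ \lambda p\big(r-\beta(L/\lambda)\big),&t=L/n.\end{cases}\tag{8}$$

**Definition.** Let $q$ be a time slice of a soliton flow, $\sigma$ a function on $\mathbb C^n\setminus0$, and $W\ge0$ a function on $\mathbb R$. A function $V$ is *$W$-close to $q(\sigma)$ with centre $\tau$* if, for all $z\ne0$ and $x>0$,
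$$x\sigma-q^*(x)-W(x-\tau)\ \le\ V\ \le\ q(\sigma)+W(q'(\sigma)-\tau).\tag{9}$$
We write $V\in\mathcal N(\varepsilon,L,\lambda)$ if, after adding a constant, $V$ is $W$-close to $Q_{\lambda,L}(s)$ with centre $L$ and
$$W(y)=\varepsilon L\cosh(y/\sqrt L).$$

Taking $x=q'(\sigma)$ in (9) gives $|V-q(\sigma)|\le W(q'(\sigma)-\tau)$. The next two lemmas give sufficient conditions for closeness.

**Lemma 2.** *Let $c,R\ge0$ and $0\le\varepsilon\le1/(8n)$. Suppose $|V-Q(s)|\le c+\varepsilon(|Q'(s)-L|-R)_+^2$. Then $V$ is $W$-close to $Q(s)$ with centre $L$, for $W(y)=c+2\varepsilon(|y|-R)_+^2$.*

*Proof.* Combine (6) with $(|Q'-L|-R)_+^2\le2(|x-L|-R)_+^2+2(x-Q')^2$. ∎

**Lemma 3.** *Fix $\delta\in(0,\frac12]$ and $M$, and let $L$ be large in terms of $n,\delta,M$. Let $g$ be convex and nondecreasing, with $g(0)=0$, $g'(0)=L$, and $|g''-n|\le\delta$ on $|r|\le L^{4/5}$. Suppose $g(r)\le(L+r)^M$ and $g^*(r)\le(L+r)^M$ for $r\ge0$. If*
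$$g(\sigma-\delta)-\delta L\le V\le g(\sigma+\delta)+\delta L,$$
*then $V$ is $W$-close to $Q_{1,L}(\sigma)$ with centre $L$, for $W=C\delta L\cosh(y/\sqrt L)$.*

*Proof.* Write $Q=Q_{1,L}$. We have $V\ge x\sigma-g^*(x)-\delta x-\delta L$. So it suffices to bound from above, by $C\delta L\cosh(y/\sqrt L)$, the two quantities
$$g(r+\delta)-Q(r)\quad\text{with }y=Q'(r)-L,\qquad\qquad (g^*-Q^*)(L+y).$$
If $|y|\le L^{3/4}$, both second derivatives are within $\delta$ of $n$ on the relevant interval. Taylor's formula bounds both quantities by $C\delta(L+y^2)$.

If $|y|>L^{3/4}$, both are bounded above by a fixed polynomial in $|y|$, because $r\le2y_+$, $-Q\le Q^*(0)\le CL^2$ and $Q^*\ge0$. In this range $\cosh(y/\sqrt L)\ge\cosh(|y|^{1/3})$, which dominates for large $L$. ∎

## 4. Closeness is preserved

If $\sigma=s+\chi$ with $\omega_\chi>0$, a computation in the coordinates $z=e^\zeta(1,w)$ gives
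$$\det\big(f(\sigma)_{i\bar j}\big)=f''(f')^{n-1}e^{E-n\sigma},\qquad E=E(\chi).\tag{10}$$

Let $\tau=L-nt$ for $0\le t\le T$. We consider two cases.

- $\sigma=s$. Then $E=0$, we put $K=0$, and $\tau$ may have any sign.
- $\tau>0$ and $\sigma=s+\chi$, where $\chi$ is smooth on $\mathbb P^{n-1}\times[0,T]$, $\omega_\chi>0$ and $\tau\chi_t=E$. We put $K=\sup|\chi_t|$.

In both cases $E=\tau\sigma_t$ and $|\sigma_t|\le K$.

**Lemma 4.** *Let $W(y,t)\ge0$ be smooth and convex in $y$, with*
$$W_t\ge2nW_{yy}+K(|y|+2n|W_y|).\tag{11}$$
*Let $U$ be a solution and $q$ a soliton flow. If $U(\cdot,t)$ is $W(\cdot,t)$-close to $q(\sigma,t)$ with centre $\tau$ at $t=0$, then the same holds for all $t\in[0,T]$.*

*Proof.* Write $\theta$ for $\theta_\lambda(x)$, and $y=x-\tau$.

*Upper bound.* Here $x=q'(r,t)$, so at fixed $r$ we have $y_t=\theta_x+(n-1)\theta/x$. The function $F=W+\delta e^{y+2n(1+K)t}$ also satisfies (11). Put $f=q+F(y,t)$. Then
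$$f'=x+\theta F_y,\qquad f''=\theta(1+\theta_xF_y+\theta F_{yy}).$$
The function $U-f(\sigma,t)+\delta(s-t)$ tends to $-\infty$ as $z\to0$ and as $z\to\infty$. Suppose its maximum occurs at a positive time. There $0<i\partial\bar\partial U\le i\partial\bar\partial f(\sigma)$. By (10) and $\log(1+v)\le v$,
$$q_t+F_yy_t+F_t+f'\sigma_t+\delta\le U_t\le q_t+F_yy_t+\theta F_{yy}+E .$$
Hence $F_t+\delta\le\theta F_{yy}-\sigma_t(y+\theta F_y)$, contradicting (11). So the maximum occurs at $t=0$, where it is at most $\delta\sup(s-e^y)$. Let $\delta\to0$.

*Lower bound.* Now treat $y\in(-\tau,R)$ as an independent variable, with $R$ large and $x=y+\tau$. Put
$$F=W-\delta\sqrt x+\frac{M(1+t)}{R-y},\qquad \Psi(z,y,t)=x\sigma-U-q^*(x,t)-F .$$
Each of the three terms of $F$ is convex in $y$. For $v,w\ge0$ we have $\log(1+v+w)\le v+3w^{1/3}$. Since $\theta\le\min(x,2n)$, this gives
$$F_t-\log(1+\theta F_{yy})\ge W_t-2nW_{yy}+\frac{(2n-1)\delta}{4\sqrt x}+\frac{M-3(4nM(1+T))^{1/3}}{R-y}>K|y|\tag{12}$$
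for a large $M=M(n,T)$.

At $t=0$ we have $\Psi\le\delta\sqrt{R+L}$. Suppose that $\sup\Psi$ is larger. We first show that the supremum is attained.

Since $\Psi\to-\infty$ as $z\to\infty$ or $y\to R$, a maximising sequence has a limit point $(z_0,x_0,t_0)$. Suppose $x_0=0$. Then
$$\sup\Psi\le A:=-U(z_0,t_0)-q^*(0,t_0)-F(-\tau(t_0),t_0).$$
If $t_0=0$, letting $x\to0$ in (9) gives $A\le0$, a contradiction. If $t_0>0$, choose $z$ with $|z-z_0|=x$. For small $x>0$ we get $\Psi\ge A+\delta\sqrt x-O(x|\log x|)>A$, again a contradiction. So $x_0>0$. This forces $z_0\ne0$, and the supremum is attained with $t_0>0$.

At that point $\sigma=q^*_x+F_y$. Let $g$ be the Legendre transform of $q^*+F$ in $x$. Then $g(\sigma)-U$ has a local maximum at $z_0$, where $g'=x$ and $g''=\theta/(1+\theta F_{yy})$. By (10),
$$U_t\ge\log\theta+(n-1)\log x-\log(1+\theta F_{yy})-n\sigma+E .$$
Also $q^*_t=-\log\theta-(n-1)\log x+nq^*_x$. Differentiating at fixed $z$ and $y$, we obtain
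$$0\le\Psi_t=-n\sigma+x\sigma_t-U_t-q_t^*+nq_x^*-F_t\le\log(1+\theta F_{yy})+y\sigma_t-F_t .$$
This contradicts (12). Thus $\Psi\le\delta\sqrt{R+L}$. Let $\delta\to0$ and then $R\to\infty$. ∎

## 5. Closeness improves

**Lemma 5.** *There are $\kappa\in(0,\frac14)$ and $\varepsilon_*,L_*,C>0$, depending only on $n$, with the following property. Let $U$ be a solution with $U(\cdot,0)\in\mathcal N(\varepsilon,L,\lambda)$, where $0<\varepsilon\le\varepsilon_*$, $L\ge L_*$ and $\lambda\in[\frac34,\frac32]$. Then*
$$U\big(D_bB\,\cdot\,,(1-\kappa)L/n\big)\in\mathcal N(\varepsilon/2,\kappa L,\tilde\lambda)$$
*for some $\tilde\lambda$, $b$ and $B\in GL_n(\mathbb C)$ satisfying*
$$|\tilde\lambda-\lambda|+|B-I|+L^{-1/2}\big|b-\beta(L/\lambda)+\beta(\kappa L/\lambda)\big|\le C\varepsilon .$$

*Proof.* The constants $C$ below do not depend on $\kappa$, which is fixed in Step 4. Consider any sequence of data with $\varepsilon\to0$ and $L\to\infty$; we omit the index. It suffices to prove the conclusion for all late terms of a subsequence. We may assume $n\lambda\to\mu$.

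**Step 1: linearisation.** Let $q$ be the soliton flow from $Q_{\lambda,L}$. Normalise the additive constant in $U$ and apply Lemma 4 with $\sigma=s$ and $W=\varepsilon Le^{2nt/L}\cosh(y/\sqrt L)$. For $t\le L/n$,
$$U(\cdot,t)\text{ is }e^2\varepsilon L\cosh(y/\sqrt L)\text{-close to }q(s,t)\text{ with centre }\tau.\tag{13}$$

Put $\xi=s/\sqrt L$, $\bar t=t/L$ and $\rho=\tau/L=1-n\bar t$. The function $y=q'(s,t)-\tau$ satisfies $y(0,0)=0$, $0\le y_t\le C/q'$ and $y_s=\theta_\lambda(q')$. Hence $y/\sqrt L\to\mu\xi$, locally uniformly for $\rho\in(0,1]$.

Use the covering coordinates $z=e^{\sqrt L\zeta}(1,w)$ and their unitary images. In them $\xi=2\operatorname{Re}\zeta+L^{-1/2}\log(1+|w|^2)$, and
$$L^{-1}i\partial\bar\partial q=\frac{q'}L\,\omega_{FS}+q''\,i\partial\xi\wedge\bar\partial\xi\ \longrightarrow\ \rho\,\omega_{FS}+\mu\,i\,d\zeta\wedge d\bar\zeta$$
locally smoothly in $(\zeta,w,\bar t)$.

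The function $(U-q)/L$ solves the equation in (R) for this background and the time $\bar t$. By (13) it is locally $O(\varepsilon)$. So $(U-q)/(\varepsilon L)$ subconverges locally smoothly for $0<\rho<1$. Its period in $\operatorname{Im}\zeta$ is $2\pi/\sqrt L\to0$. The limit $v$ is therefore a function on $\mathbb P^{n-1}\times\mathbb R$, and
$$v_{\bar t}=\mu^{-1}v_{\xi\xi}+\rho^{-1}\Delta_{FS}v,\qquad |v|\le e^2\cosh(\mu\xi).$$

**Step 2: the limit.** The eigenvalues of $-\Delta_{FS}$ are $k(k+n-1)$, that is, $0,n,2n+2,\dots$. The eigenfunctions with eigenvalue $n$ are $Y_H=\langle Hz,z\rangle/|z|^2$, with $H$ Hermitian and traceless. Decompose accordingly:
$$v=v_0+\rho\,Y_{H(\xi,\bar t)}+v_\perp .$$
For $n=1$ only $v_0$ occurs.

Both $v_0$ and $H$ solve the heat equation $f_{\bar t}=\mu^{-1}f_{\xi\xi}$. They grow at most exponentially in $\xi$, and at $\rho=\frac12$ they are bounded by $C\cosh(\mu\xi)$. The heat kernel formula bounds their $\xi$-derivatives up to order three by $C$ for $|\xi|\le5$ and $\rho\le\frac14$.

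By the spectral gap, $\rho^{-4}\int_{\mathbb P^{n-1}}v_\perp^2$ is a subsolution of the same heat equation. Hence $\int v_\perp^2\le C\rho^4\cosh(2\mu\xi)$ for $\rho\le\frac12$. On $\kappa\le\rho\le2\kappa$, rescaling $\xi$ by $\sqrt\kappa$ and time by $\kappa$ gives an equation independent of $\kappa$. Interior estimates then give $|v_\perp|\le C\kappa^2$ at $\rho=\kappa$ for $|\xi|\le5$.

Taylor expansion now yields constants $\alpha_0,\alpha_1,\alpha_2$ and a constant matrix $H$, all bounded by $C$, such that at $\rho=\kappa$
$$|v-\bar v|\le C(|\xi|^3+\kappa|\xi|+\kappa^2)\quad(|\xi|\le5),\qquad \bar v=\alpha_0+\alpha_1\xi+\alpha_2\xi^2+\kappa Y_H.\tag{14}$$

**Step 3: the new soliton.** Put $b_0=\beta(L/\lambda)-\beta(\kappa L/\lambda)$, which is bounded along the sequence by (5). Let $Q=Q_{\lambda,\kappa L}$, and now write $y=Q'(s)-\kappa L$. By (8) and (13), for a suitable constant the function
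$$V=U(D_{b_0}\cdot,(1-\kappa)L/n)-\text{const}$$
is close to $Q(s)$ with centre $\kappa L$ and the weight in (13). Moreover $(V-Q(s))/(\varepsilon L)\to v|_{\rho=\kappa}$ locally uniformly.

Define
$$b_1=-\varepsilon\sqrt L\,\alpha_1/\mu,\qquad \tilde s=\log|e^{\varepsilon H/2}z|^2-b_1,\qquad \tilde\lambda=\lambda+2\varepsilon\alpha_2/n,\qquad c=\varepsilon L\alpha_0+\kappa Lb_1 .$$
With $\tilde Q=Q_{\tilde\lambda,\kappa L}$, put
$$S=\tilde Q(\tilde s)+c,\qquad S_x=x\tilde s-\tilde Q^*(x)+c,\qquad \tilde y=\tilde Q'(\tilde s)-\kappa L .$$
Here the subscript in $S_x$ is an index. We have $\tilde s+b_1-s=\varepsilon Y_H+O(\varepsilon^2)$. Setting $J=\varepsilon L\alpha_0+\kappa L(\tilde s+b_1-s)$, we find
$$S-Q(s)=J+[\tilde Q(\tilde s)-\kappa L\tilde s]-[Q(s)-\kappa Ls],$$
$$S_x-(xs-Q^*(x))=J+(x-\kappa L)(\tilde s-s)-(\tilde Q^*-Q^*)(x).$$
Now use (7), $Q''\le2n$ and $|\tilde s-s|\le C\varepsilon\sqrt L$. For all $z\neq0$ and $x>0$,
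$$|\tilde y-y|\le C\varepsilon(\sqrt L+|y|),\qquad |S-Q(s)|\le C\varepsilon(L+y^2),$$
$$|S_x-xs+Q^*(x)|\le C\varepsilon\big(L+(x-\kappa L)^2\big).$$
For bounded $\xi$ we have $y/\sqrt L\to\mu\xi$, and (7) gives $L^{-1}\partial_\lambda Q\to n\xi^2/2$. Hence $(S-Q(s))/(\varepsilon L)\to\bar v$ locally uniformly.

**Step 4: verification.** Put $\eta=\tilde y/\sqrt L$ and $\eta_x=(x-\kappa L)/\sqrt L$. The global estimates of Step 3 give
$$V-S\le C\varepsilon L\cosh2\eta,\qquad V-S_x\ge-C\varepsilon L\cosh2\eta_x.\tag{15}$$
For late terms of the sequence, (14) gives
$$|V-S|\le C\kappa^{3/2}\varepsilon L\cosh(\eta/\sqrt\kappa)\qquad\text{where }|\eta|\le2.\tag{16}$$
Fix $\kappa$ so small that $C\kappa^{3/2}\le\kappa/8$, and that $C\cosh2\eta\le\frac\kappa2\cosh(\eta/\sqrt\kappa)$ for $|\eta|\ge1$. We claim that
$$V-S\le\tfrac\kappa2\varepsilon L\cosh(\eta/\sqrt\kappa),\qquad V-S_x\ge-\tfrac\kappa2\varepsilon L\cosh(\eta_x/\sqrt\kappa).\tag{17}$$
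The first inequality follows from (15) and (16). The second follows from (15) if $|\eta_x|\ge1$. For $|\eta_x|<1$ there are two cases.

If $|\eta-\eta_x|\le\sqrt\kappa$, use (16), together with $S_x\le S$ and $\cosh(\eta/\sqrt\kappa)\le e\cosh(\eta_x/\sqrt\kappa)$.

Otherwise, move $x$ a distance $\sqrt{\kappa L}$ towards $\kappa L+\tilde y$, obtaining $\hat x>0$ with $|\eta_{\hat x}|\le2$. The function $x\mapsto S_x$ has second derivative at most $-1/(2n)$ and is maximal at $\kappa L+\tilde y$. Hence $S_{\hat x}-S_x\ge\kappa L/(4n)$. By (15),
$$V-S_x\ge\kappa L/(4n)-C\varepsilon L\ge0$$
for small $\varepsilon$.

This proves (17), which is the assertion with $b=b_0+b_1$ and $B=e^{-\varepsilon H/2}$. ∎

**Proposition 6.** *There are $\varepsilon_0,\gamma,C>0$, depending only on $n$, with the following property. Let $U$ be a solution with $U(\cdot,0)\in\mathcal N(\varepsilon,L,\lambda_0)$, where $0<\varepsilon\le\varepsilon_0$, $L\ge L_*$ and $\lambda_0\in[1,\frac54]$. Then there are $\lambda,B,b$ with*
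$$|\lambda-\lambda_0|+|B-I|+L^{-1/2}|b-\beta(L/\lambda_0)|\le C\varepsilon$$
*such that, for every ball $\Omega$ and every $m$,*
$$\|(D_bB)^*\omega(L/n)-\lambda\omega_P\|_{C^m(\Omega)}\le C_{m,\Omega}\,\varepsilon L^{-\gamma},$$
*provided $L$ is large in terms of $\Omega$.*

*Proof.* Using (2), iterate Lemma 5 at the scales $L_k=\kappa^kL$ with errors $2^{-k}\varepsilon$. Stop at the first $N$ with $L_N<L_*$. The changes in $\lambda$ sum to at most $C\varepsilon$, so all $\lambda_k$ stay in $[\frac34,\frac32]$ if $\varepsilon_0$ is small. The product $B$ of the matrices is within $C\varepsilon$ of $I$. Also $2^{-N}\le CL^{-\gamma}$, where $\gamma=\log2/\log(1/\kappa)$.

The remaining time is $L_N/n$, and $L_N\in[\kappa L_*,L_*]$. On this interval (13) shows that the transformed solution is within $C_\Omega2^{-N}\varepsilon$ of a soliton flow on a neighbourhood of $\Omega$. These soliton flows form a compact family. So (R) and (8) give the estimate with $\lambda=\lambda_N$ and
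$$b=\sum_{k<N}\Big[\beta(L_k/\lambda_k)-\beta(L_{k+1}/\lambda_k)+O(2^{-k}\varepsilon\sqrt{L_k})\Big]+\beta(L_N/\lambda_N).$$
By (5), $|\beta(L_{k+1}/\lambda_{k+1})-\beta(L_{k+1}/\lambda_k)|\le C2^{-k}\varepsilon$. The sum therefore telescopes to $\beta(L/\lambda_0)+O(\varepsilon\sqrt L)$. ∎

## 6. Proof of Theorem B

Modify $h$ on a half-line $(-\infty,r_0]$ so that it is convex, nondecreasing and bounded below. Proposition 1 gives existence and uniqueness.

Let $\chi(v)$ be the flow (F) from $\sigma_0-s$. After a linear change of coordinates of determinant one, which preserves (10), we may assume $\omega_{\chi(v)}\to\omega_{FS}$. Then $\operatorname{osc}\chi(v)\to0$, and we must prove the theorem with $B=I$.

Fix a small $\varepsilon>0$. Choose $\rho\in(0,1)$ so that $\operatorname{osc}\chi(v)\le\varepsilon$ for $v\ge\frac1n\log\frac1\rho$. Put $\delta=\varepsilon\rho$, and choose $v_0>0$ with $|\chi(v_0)-\chi(0)|\le\delta/2$. For $\sigma=s+\chi(v_0)$, the hypothesis on $U_0$ gives
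$$h(\sigma-\delta)-A\le U_0\le h(\sigma+\delta)+A\quad\text{on }\mathbb C^n\setminus0,$$
for some constant $A$.

Let $T$ be large, and put $\Lambda=\Lambda_T$ and $L=nT/\Lambda$. Then $L\sim nr_T/(\nu+1)$. Use (2) to form the solution $\hat U$ with initial value $\Lambda^{-1}(U_0\circ D_{r_T}-h(r_T))$. Its metric at time $L/n$ is $\Lambda^{-1}D_{r_T}^*\omega(T)$.

The function $g(r)=\Lambda^{-1}(h(r_T+r)-h(r_T))$ satisfies the hypotheses of Lemma 3 for large $T$:

- $g(0)=0$, $g'(0)=L$, and $g''\to n$ uniformly on $|r|\le L^{4/5}$.
- The polynomial bounds hold because $h$ and $h^*$ grow polynomially (this uses $\nu>-1$), and $r_T$ and $\Lambda^{\pm1}$ are bounded by powers of $L$.
- $A/\Lambda=AL/(nT)\le\delta L$.

So $\hat U(\cdot,0)$ is $C\delta L\cosh(y/\sqrt L)$-close to $Q_{1,L}(\sigma)$ with centre $L$.

For $\rho L\le\tau\le L$ set
$$\sigma=s+\chi\big(v_0+\tfrac1n\log(L/\tau)\big),\qquad W=C\delta Le^{3nt/L}\cosh(y/\sqrt L).$$
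Then $\tau\sigma_t=E$, and $KL$ is bounded independently of $T$. We have
$$W_t-2nW_{yy}=nW/L,\qquad |y|\le W/(C\delta\sqrt L),\qquad |W_y|\le W/\sqrt L.$$
Hence (11) holds for large $T$, and Lemma 4 applies.

Consider the time when $\tau=\rho L$. By (8) and the choice of $\rho$, after a dilation bounded independently of $T$ and the addition of a constant, $\hat U$ is $W$-close to $Q_{1,\rho L}(\tilde\sigma)$ with $|\tilde\sigma-s|\le\varepsilon$. Replacing $\tilde\sigma$ by $s$ in (9) changes the main terms by at most $C\varepsilon(\rho L+|y|)$. It changes the argument of $W$ by at most $2n\varepsilon$. Since $\delta L=\varepsilon\rho L$, the dilated function lies in $\mathcal N(C\varepsilon,\rho L,1)$.

Apply Proposition 6 for the remaining time $\rho L/n$. Since $\beta(\rho L)=O(\log L)$, we obtain $b(T)$ with
$$\limsup_{T\to\infty}\frac{|b(T)-r_T|}{\sqrt L}\le C\varepsilon,\qquad \limsup_{T\to\infty}\big\|\Lambda_T^{-1}D_{b(T)}^*\omega(T)-\omega_P\big\|_{C^m(\Omega)}\le C_{m,\Omega}\,\varepsilon .$$
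A diagonal argument with $\varepsilon\to0$ completes the proof. ∎

## 7. Proof of Theorem A

**Part 1.** Apply Theorem B with $h=p$ and $\sigma_0=s$. Here $\Lambda_t\to1$ and $r_t=a(nt)=t+O(\log t)$.

**Part 2.** We may assume $u_0\not\equiv0$. Put $L=nt$ and
$$\varepsilon=\sup\frac{|u_0|}{L+(\varphi-L)^2}.$$
Treating $\varphi\le L/2$ and $\varphi\ge L/2$ separately, we get $\varepsilon=o(L^{-1/2})$ if $u_0=o(\sqrt s)$. In the same way $\varepsilon=O(L^{\alpha-1})$ if $u_0=O(s^\alpha)$ with $-1\le\alpha<\frac12$.

By Lemma 2, $U_0\circ D_{a(L)}\in\mathcal N(4\varepsilon,L,1)$. The total dilation parameter from Proposition 6 is
$$a(L)+\beta(L)+O(\varepsilon\sqrt L)=t+O(\varepsilon\sqrt L).$$
Hence $D_t^*\omega(t)-\omega_P=O(\varepsilon\sqrt L)$ in $C^\infty_{\rm loc}$.

**Part 3.** Put $A=\sup|u_0|$, fix $R>0$, and let $\delta=\sup_{\{\varphi\ge R\}}|u_0|$. We use Lemma 4 with $\sigma=s$, $L=0$, $q=p(r-t)-nt^2/2$ and
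$$W=\delta+A\exp\Big(\frac{R+\sqrt{4nA}-y}{4}+\frac{nt}8\Big).$$
This weight satisfies (11).

At $t=0$ the upper bound in (9) is clear. The lower bound is clear if $\varphi\ge R$ or $x\le R+\sqrt{4nA}$. In the remaining case $(x-\varphi)^2/(4n)\ge A$, so it follows from (6).

Since $y=x+nt\ge nt$, we conclude that
$$|u(t)|\le\delta+Ae^{(R+\sqrt{4nA})/4-nt/8}.$$
For a given $t$, choose $R=nt/4$. This is the stated bound.

Near a point $(z_1,0)$ where $\varphi=x_0$ is large, use the chart $z=z_1e^\zeta(1,w/\sqrt{x_0})$. In these charts $\omega_P=\varphi\,\omega_{FS}+\varphi'\,i\partial s\wedge\bar\partial s$ is uniformly positive, with uniformly bounded derivatives. Applying (R) on $[t-1,t]$, in these charts and their unitary images and on a fixed ball, gives uniform convergence of all derivatives.

**Part 4.** For Part 3, take a nonzero constant. For Parts 1 and 2 we construct examples with $u_0=O(s^{d/2})$, where $d=2$ and $d=1$ respectively.

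Let $R$ be large, $M\gg R^2$ and $L_j=4^jM$, and let $\delta>0$ be small. For odd $j$ put $S_j=P$. For even $j$ put
$$S_j=\begin{cases}p(a(L_j))+Q_{1+\delta,L_j}(s-a(L_j)),&d=2,\\ p(s+\delta)-\delta L_j,&d=1.\end{cases}$$
Write $y_j=\varphi-L_j$. By (7) and $p''\le n$,
$$|S_j-P|\le C\delta(1+|y_j|)^d,\qquad |S_j'-\varphi|\le C\delta(1+|y_j|)^{d-1}.$$
On $|y_j|\le2R\sqrt{L_j}$, each higher $s$-derivative of $S_j-P$ is $O(\delta)$.

Take a cutoff $\psi$ equal to $1$ on $[-1,1]$ and supported in $[-2,2]$, and set
$$u_0=\sum_j\psi\Big(\frac{y_j}{R\sqrt{L_j}}\Big)(S_j-P).$$
The supports are disjoint. We have $u_0=O(s^{d/2})$, $|u_0'|\le C\delta\varphi$, and $|u_0^{(k)}|\le C_k\delta$ for $k\ge2$. So $\omega(0)$ is a smooth $U(n)$-invariant metric that is $C\delta$-close to $\omega_P$. The charts of Part 3 show that it has bounded curvature.

The difference $U_0-S_j$ vanishes for $|y_j|\le R\sqrt{L_j}$. Elsewhere it is at most $C\delta|y_j|^d$ in absolute value, and there $|S_j'-L_j|\ge\frac34|y_j|$. Therefore
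$$|U_0-S_j|\le C\delta L_j^{(d-2)/2}\big(|S_j'-L_j|-\tfrac12R\sqrt{L_j}\big)_+^2 .$$
Note also that
$$\big(|y|-\tfrac12R\sqrt L\big)_+^2\le\frac{4y^4}{R^2L}\le CR^{-2}L\cosh(y/\sqrt L).$$
After the dilation that moves $\{S_j'=L_j\}$ to $\{s=0\}$, Lemma 2 shows that Proposition 6 applies at scale $L_j$, with $\varepsilon=C\delta R^{-2}L_j^{(d-2)/2}$. Put $t_j=L_j/n$.

If $d=2$, the scalar curvature of $\omega(t_j)$ at the origin is $\lambda^{-1}$ times that of $\omega_P$, up to $o(1)$. Here $\lambda=1+\delta+O(\delta R^{-2})$ for even $j$, and $\lambda=1+O(\delta R^{-2})$ for odd $j$. For large $R$ this curvature has no limit, so no choice of dilations gives convergence.

If $d=1$, the total dilation parameter is $t_j-\delta+O(\delta R^{-2})$ for even $j$, and $t_j+O(\delta R^{-2})$ for odd $j$. Also $\lambda\to1$ and $B\to I$. So at the origin, up to $o(1)$, the metric $D_{t_j}^*\omega(t_j)$ alternates between $e^{\delta+O(\delta R^{-2})}\omega_P$ and $e^{O(\delta R^{-2})}\omega_P$. For large $R$ it has no limit. ∎

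## 8. Proof of Theorem C

Write $\omega_0=\omega_P+i\partial\bar\partial u$ with $u$ smooth and real. Let $\bar u$ be the average of $u$ under $z\mapsto e^{i\vartheta}z$. We first show that $u-\bar u$ is bounded modulo a pluriharmonic function.

The function $f=u_{i\bar j}z^i\bar z^j$ is bounded, because $P_{i\bar j}z^i\bar z^j=\varphi'\le n$. It satisfies $\partial_\zeta\partial_{\bar\zeta}\,u(e^\zeta z)=f(e^\zeta z)$. On the cylinder $\mathbb C/2\pi i\mathbb Z$, consider the integrable kernel
$$G(\zeta)=\tfrac2\pi\big(\log|1-e^\zeta|-(\operatorname{Re}\zeta)_+\big).$$
It has zero mean on each circle $\operatorname{Re}\zeta=\text{const}$. The distribution $G_{\zeta\bar\zeta}$ is the Dirac mass at $0$ minus the uniform probability measure on $\operatorname{Re}\zeta=0$. Therefore
$$F(z)=u-\bar u-\int G(\zeta)f(e^{-\zeta}z)\,dA(\zeta)=u-\bar u+O(1)$$
is harmonic on each punctured complex line through $0$. It is also continuous on $\mathbb C^n\setminus0$, is bounded near $0$, and has zero circle averages.

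Let $F_k$ and $u_k$ be the Fourier components for the circle action. For $k\ge1$, $F_k$ is homogeneous of degree $k$. Hence
$$F_k(z)=\lim_{R\to\infty}R^{-k}u_k(Rz)$$
locally uniformly. On compact subsets of $\mathbb C^n\setminus0$, the complex Hessian of $u_k(R\,\cdot)$ is $O(\log R)$, since the same holds for $P(R\,\cdot)$. So $F_k$ is pluriharmonic, and so is $F_{-k}=\overline{F_k}$.

By Fejér's theorem $F$ is pluriharmonic, and it extends across $0$. Take $U_0=P+u-F$. This is a potential of $\omega_0$, and $U_0=P+\bar u+O(1)$.

Regard $\bar u$ as a function on $\mathbb R\times\mathbb P^{n-1}$. For large $s$ we have $|\bar u_{ss}|\le n\delta$, and hence $|\bar u_s|\le C\delta s$. On $\ker\partial s$,
$$i\partial\bar\partial\bar u=\bar u_s\,\omega_{FS}+i\partial\bar\partial_{\mathbb P^{n-1}}\bar u,\qquad \omega_P=\varphi\,\omega_{FS}.$$
Thus $|\Delta_{FS}\bar u|\le C\delta s$. By Green's formula on $\mathbb P^{n-1}$, $\bar u$ differs from its mean $m(s)$ by at most $C\delta s$. With $h=p+m$, we obtain for large $s$
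$$|U_0-h(s)|\le C\delta s,\qquad |h''-n|\le C\delta .$$

Modify $h$ on a half-line as in Section 6. Proposition 1 gives existence and uniqueness. For large $t$, put $L=nt$ and define $r_t$ by $h'(r_t)=L$. Lemma 3, with $g(r)=h(r_t+r)-h(r_t)$ and with $C\delta$ in place of $\delta$, gives
$$U_0\circ D_{r_t}\in\mathcal N(C\delta,L,1).$$
Proposition 6 now proves the first assertion.

If $|\omega_0-\omega_P|_{\omega_P}\to0$ at infinity, the same $U_0$ works for every $\delta>0$. We may then let $\delta\to0$ as $t\to\infty$. This gives $\lambda\to1$ and $B\to I$ in Proposition 6, which is the second assertion. ∎

## References

[Br] S. Brendle, *Ancient solutions to the Ricci flow in dimension 3*, Acta Math. 225 (2020).

[Ca] H.-D. Cao, *Existence of gradient Kähler–Ricci solitons*, in Elliptic and Parabolic Methods in Geometry, A K Peters, 1996.

[Ch] L. Chen, *Stability of asymptotically conical gradient Kähler–Ricci expanders*, arXiv:2510.06850.

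[CS] A. Chau, O. C. Schnürer, *Stability of gradient Kähler–Ricci solitons*, Comm. Anal. Geom. 13 (2005).

[CSz] T. C. Collins, G. Székelyhidi, *The twisted Kähler–Ricci flow*, arXiv:1207.5441.

[De] A. Deruelle, *Stability of non compact steady and expanding gradient Ricci solitons*, arXiv:1404.2390.

[DL] E. Di Nezza, C. H. Lu, *Uniqueness and short time regularity of the weak Kähler–Ricci flow*, arXiv:1411.7958.

[GZ] V. Guedj, A. Zeriahi, *Regularizing properties of the twisted Kähler–Ricci flow*, arXiv:1306.4089.

[Hs] S.-Y. Hsu, *Large time behaviour of solutions of the Ricci flow equation on $\mathbb R^2$*, Pacific J. Math. 197 (2001).

[LT] L. Lavoyer, A. Thompson, *Linear stability of steady and expanding Kähler–Ricci solitons*, arXiv:2609.21472.

[MW] L. Ma, I. Witt, *Stability of cigar soliton*, arXiv:1112.6073.

[NO] K. Naff, T. Ozuch, *Linear stability and instability of Kähler Ricci solitons*, arXiv:2511.15885.

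[Sa] O. Savin, *Small perturbation solutions for elliptic equations*, Comm. Partial Differential Equations 32 (2007).

[ST] J. Song, G. Tian, *The Kähler–Ricci flow through singularities*, arXiv:0909.4898.

[SW] M. Sherman, B. Weinkove, *Interior derivative estimates for the Kähler–Ricci flow*, Pacific J. Math. 257 (2012).

[Wa] Y. Wang, *Small perturbation solutions for parabolic equations*, arXiv:1111.5888.

[Wu] L.-F. Wu, *The Ricci flow on complete $\mathbb R^2$*, Comm. Anal. Geom. 1 (1993).
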